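\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gft}{\mathtt{GFT}}
\newcommand{\opt}{\mathtt{OPT}}
\newcommand{\wel}{\mathtt{Wel}}
\newcommand{\prof}{\mathtt{Prof}}
\newcommand{\cM}{\mathcal{M}}

\title{Approximately Efficient Trade\\ with Many Sellers and Subadditive Buyers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask what fraction of the first-best gains from trade (GFT) is achievable by a Bayesian incentive compatible, interim individually rational, ex-ante weakly budget-balanced mechanism when buyers have combinatorial valuations. With one additive seller and independent items, Rubinstein, Tan and Zhou obtained $1/44$ for one XOS buyer and about $1/1033$ for many. A later theorem of Bergemann, Cai, Wang, Wu and Xu implies the optimal fraction $1/2$ for one seller. It does not cover an XOS buyer who purchases from several sellers.

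We prove that $1/8$ is achievable with \emph{any number of additive sellers} and any number of buyers that are \emph{subadditive} over independent items. The independence assumption is needed: without it, no constant is achievable even for one submodular buyer. We also show that the random-offerer mechanism, for which Rubinstein, Tan and Zhou proved the bound $1/44$, has worst-case guarantee exactly $1/e$ over arbitrary valuations. This guarantee extends to many buyers.
\end{abstract}

\tableofcontents

\section{Introduction}

By the Myerson--Satterthwaite theorem \cite{MS83}, a market that receives no subsidy must in general give up some gains from trade (GFT). This paper bounds the loss in markets with three features:
\begin{itemize}
\item \textbf{Multi-dimensional types.} Buyers and sellers hold private information about many items, so optimal mechanisms have no usable description.
\item \textbf{Combinatorial valuations.} What a buyer gains from an item depends on the other items she receives.
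\item \textbf{Many sellers.} A buyer may assemble her bundle from several owners, each of whom must be given an incentive to tell the truth.
\end{itemize}

Rubinstein, Tan and Zhou \cite{RTZ26} treated the first two features. They consider one additive seller and XOS buyers, with all item types and costs independent. For one buyer, they show that the \emph{random-offerer} mechanism, an even mixture of the seller-optimal and buyer-optimal mechanisms, obtains $1/44$ of the first best. For many buyers, under regularity assumptions, a modified mechanism obtains about $1/1033$.

Bergemann, Cai, Wang, Wu and Xu \cite{BCWWX26} then proved that $1/2$ is achievable whenever types are finite and values and costs are additive over a downward-closed family of bilateral trades. With a single additive seller, the sale of a whole bundle can be declared to be one trade. Their theorem therefore gives the optimal constant $1/2$ in the setting of \cite{RTZ26}. This encoding fails when a bundle involves two sellers. The theorem also leaves open how well the random offerer performs.

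\subsection{Our Results}

We first settle the performance of the random offerer. Throughout, types are independent across agents and have finite means. We call a mechanism \emph{admissible} if it is Bayesian incentive compatible (BIC), interim individually rational (IIR), and ex-ante weakly budget balanced (WBB).

\begin{theorem*}[Informal; Theorem~\ref{thm:ro}]
With one additive seller and any number of buyers with arbitrary valuations, the random-offerer mechanism is admissible and obtains at least $1/e$ of the first-best GFT. Items may be correlated. The constant $1/e$ is tight already for one unit-demand buyer.
\end{theorem*}

The theorem holds in all the markets of \cite{BCWWX26}. In particular, the mechanism that maximizes the buyers' joint profit can be implemented without a deficit, so the restriction that \cite{RTZ26} place on the buyers' side can be lifted.

\paragraph{Extension to many sellers.}
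Our main result concerns markets with all three features.

\begin{theorem*}[Informal; Theorem~\ref{thm:main}]
With any number of additive sellers, and any number of buyers that are subadditive over independent items, some admissible mechanism obtains at least $1/8$ of the first-best GFT.
\end{theorem*}

Compared with the main theorem of \cite{RTZ26}, this allows many sellers, replaces XOS by subadditive, lets each seller's costs be correlated, and drops the regularity assumptions. To our knowledge, no constant was known with many sellers even for a single submodular buyer. For finite type spaces, truthful reporting is moreover a dominant strategy for the buyers.

With one seller, the buyers' item types need not be independent. With many sellers the situation is different.

\begin{theorem*}[Informal; Theorem~\ref{thm:impossible}]
With many single-item sellers and one submodular buyer whose valuation is correlated across items, admissible mechanisms cannot guarantee any constant fraction of the first-best GFT.
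\end{theorem*}

\paragraph{What we do not prove.}
The best constant in the main theorem lies between $1/8$ and the single-item bound $1/2$ of \cite{LQRW26}, and we do not determine it. Our mechanisms are defined by optimization problems, and we make no claim that they are simple or efficiently computable. Finally, our offerer need only satisfy the responder's \emph{Bayesian} constraints, as in the profit benchmarks of \cite{RTZ26}. Their bound $1/44$ also holds for an offerer who must post a menu after seeing her type. We do not analyze that variant.

\subsection{Related Work}

\paragraph{Multi-dimensional markets.}
Cai, Goldner, Ma and Zhao \cite{CGMZ21} gave a polylogarithmic approximation to the second best for one constrained-additive buyer and many single-item sellers. The closest works to ours are \cite{RTZ26} and \cite{BCWWX26}. The latter covers constrained-additive buyers with many sellers, because there the constraint is public and can be imposed on the allocation. Constant approximations to \emph{welfare}, a weaker objective, are known for two-sided combinatorial markets \cite{CGK20,DFL21}.

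\paragraph{Single-dimensional markets.}
The random offerer was introduced in \cite{BCWZ17}. Its first constant guarantee against the first best \cite{DMSW22} was improved to $1/3.15$ \cite{Fei22}, extended to matching markets \cite{BRTW26}, and improved to $1/\pi$ in bilateral trade \cite{Jo26}. Bei, Wu and Zhou \cite{BWZ26} proved that $1/e$ is the exact ratio in matching markets, using many agents for tightness. For a single item the ratio lies in $[1/e,0.437)$ \cite{BWZ26,SC26}. The optimal mechanism has worst-case ratio $1/2$ in bilateral trade \cite{LQRW26} and in matching markets \cite{BLWZ26,LQW26}.

\paragraph{Techniques.}
We use the duality of \cite{CDW21,BCWZ17}. Reading a dual solution as a Markov chain, together with the density bound, recovery identity and coupling that we use, is due to \cite{BCWWX26}. Our $1/e$ bound applies the contraction and weights of \cite{BWZ26} to these chains. Pricing an item at the cost of a worse type goes back to \cite{DMSW22,Fei22}. Section~\ref{sec:menus} draws on core--tail arguments \cite{BILW20,RW18,RTZ26}, threshold rules for prophet inequalities and delegated search \cite{SC84,KK18}, and the posted-price analysis of \cite{FGL15}. The main new ingredient is the decomposition in Section~\ref{sec:many}, which reduces the two-sided problem to collecting publicly known margins from the buyers.

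\section{Preliminaries}\label{sec:prelim}

A \emph{market} has finitely many buyers and sellers and a finite set $O$ of outcomes, including the no-trade outcome $\varnothing$. Agent $a$ has a private type $t_a$, drawn from a public prior $f_a$ on a standard Borel space $T_a$, independently of the other agents. A buyer has a value $v_a(t_a,o)\ge0$ and a seller has a cost $c_a(t_a,o)\ge0$ for each outcome $o$. These are measurable, have finite means, and vanish at $\varnothing$. Put $w_a=v_a$ for buyers and $w_a=-c_a$ for sellers. The first best is
\[
\gft^*=\E\Big[\max_{o\in O}\sum_a w_a(t_a,o)\Big].
\]
The market is \emph{finite} if each $T_a$ is finite and $f_a>0$. We study two kinds of markets.

\begin{definition}[Combinatorial market]
There are $m$ items, each owned by one seller. An outcome gives disjoint bundles $S_1,\dots,S_n$ to the $n$ buyers, and buyer $i$ has value $v_i(t_i,S_i)$, with $v_i(t_i,\varnothing)=0$. Each item $j$ has a cost $c_j\geq 0$ determined by its owner's type, and sellers are additive. Buyer $i$ is \emph{subadditive over independent items} \cite{RW18} if:
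\begin{enumerate}
\item $t_i=(t_{ij})_{j\in[m]}$ has independent coordinates;
\item $v_i(t_i,S)$ depends only on $(t_{ij})_{j\in S}$;
\item $v_i(t_i,S\cup S')\le v_i(t_i,S)+v_i(t_i,S')$ for all $S,S'$.
\end{enumerate}
\end{definition}

This class contains XOS over independent items. For a vector $y$ indexed by items, we write $y(S)=\sum_{j\in S}y_j$.

\begin{definition}[Trade market \cite{BCWWX26}]
There is a finite set of trades, each between one buyer and one seller. The outcomes form a downward-closed family of sets of trades. Trade $j$ has a value $v_j$ determined by its buyer's type and a cost $c_j$ determined by its seller's type. Values and costs add over the executed trades.
\end{definition}

A combinatorial market with one seller and arbitrary valuations is a trade market. The trades are the pairs (buyer, nonempty bundle), and a set of trades is feasible if its buyers are distinct and its bundles are disjoint. So is any market with one buyer and one seller: the trades are the outcomes other than $\varnothing$, and at most one is executed.

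\paragraph{Mechanism notation.}
A mechanism maps reports to a lottery $x(t)$ over $O$ and to payments. Utilities are quasilinear, and $\gft=\E\sum_a w_a(t_a,x(t))$. Let $X_a(t_a)=\E_{t_{-a}}[x(t)]$, let $u_a(t_a)$ be the interim utility under truthful reporting, and let $U_a=\E[u_a(t_a)]$. The three requirements for admissibility are
\begin{align}
u_a(t_a')&\ge u_a(t_a)+\langle w_a(t_a')-w_a(t_a),X_a(t_a)\rangle &&\text{for all }a,t_a,t_a',\tag{BIC}\\
u_a(t_a)&\ge0&&\text{for all }a,t_a,\tag{IIR}\\
\gft-\textstyle\sum_aU_a&\ge0.\tag{WBB}
\end{align}
The left side of (WBB) is the expected budget surplus. A mechanism is \emph{buyer-truthful} if each buyer's incentive and participation constraints hold for every fixed report of the other agents. That is, it is dominant-strategy incentive compatible and ex-post individually rational for the buyers, in expectation over the lottery.

We allow signed payments. Appendix~\ref{app:general} shows that payments can be made nonnegative, and that our guarantees pass from finite markets to general ones.

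\subsection{Dual Solutions as Markov Chains}

In this subsection the market is finite. The first two lemmas and the planting construction follow \cite{CDW21,BCWWX26}; we include the short proofs.

For $\beta\ge0$, a \emph{$\beta$-generator} for agent $a$ is a $T_a\times T_a$ matrix $L$ with nonnegative off-diagonal entries and zero row sums, such that $f_aL\le\beta f_a$. Here $f_a$ is a row vector. The matrix acts on functions of the type by $(Lg)(t)=\sum_{t'\neq t}L(t,t')(g(t')-g(t))$.

\begin{lemma}[Duality]\label{lem:dual}
\begin{enumerate}
\item[(a)] If a mechanism is BIC and IIR for $a$ and $L$ is a $\beta$-generator, then $\E[(Lw_a)(t_a,x(t))]\le\beta U_a$.
\item[(b)] Let $I$ be a set of agents. Let $\mathcal P$ be a polyhedron whose points specify an allocation rule and payments for the agents outside $I$, and let $\Phi$ be linear on $\mathcal P$. Consider maximizing $\Phi-\beta\sum_{a\in I}U_a$ over $\mathcal P$ and over payments that are BIC and IIR for $I$. If the optimum is finite, there are $\beta$-generators $L_a$ such that it equals
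\[
\max_{\mathcal P}\Big(\Phi-\sum_{a\in I}\E\big[(L_aw_a)(t_a,x(t))\big]\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply the constraint (BIC) for the pair $t_a\ne t_a'$ by $f_a(t_a)L(t_a,t_a')$ and sum. This gives
\begin{equation}\label{eq:slack}
f_aLu_a-\E[(Lw_a)(t_a,x(t))]\ge0 .
\end{equation}
Since $u_a\ge0$, we have $f_aLu_a\le\beta U_a$, which proves (a).

For (b), take $u_a\geq0$ as variables and apply strong LP duality to the constraints (BIC). Write the optimal multipliers as $f_a(t_a)L_a(t_a,t_a')$ and choose the diagonal so that rows sum to zero. The Lagrangian adds the left side of \eqref{eq:slack} to the objective, so its terms involving $u_a$ are $(f_aL_a-\beta f_a)u_a$. These are bounded above on $u_a\ge0$ only if $f_aL_a\le\beta f_a$, and then their maximum is zero.
\end{proof}

A generator defines a continuous-time Markov chain on $T_a$ with transition matrices $e^{rL}$.

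\begin{lemma}[Density bound]\label{lem:density}
If $L$ is a $\beta$-generator, then $f_ae^{rL}\le e^{\beta r}f_a$ for all $r\ge0$.
\end{lemma}

\begin{proof}
The derivative of $e^{-\beta r}f_ae^{rL}$ is $e^{-\beta r}(f_aL-\beta f_a)e^{rL}\le0$.
\end{proof}

\paragraph{Planting.}
Let $t_a'$ be a random type with law $\nu\le f_a/\rho$, where $0<\rho\le1$. To \emph{plant it with probability $\rho$}, toss a fresh coin with heads probability $\rho$. On heads, set $\hat t_a=t_a'$ and call $a$ \emph{planted}. On tails, draw $\hat t_a$ from $(f_a-\rho\nu)/(1-\rho)$. Then $\hat t_a$ has law $f_a$. If independent types are planted independently, the resulting profile has the true prior.

\paragraph{VCG against fixed costs.}
In both kinds of markets an outcome splits into parts $o_i$, one per buyer, and deleting a part preserves feasibility. Let $\psi$ assign real numbers to items (or trades), independently of the buyers' reports. Put $V=\max_o\sum_i(v_i(t_i,o_i)-\psi(o_i))$, and let $V_{-i}$ be the same maximum with $o_i=\varnothing$.

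\begin{lemma}\label{lem:vcg}
Choosing any maximizer $o$ and charging buyer $i$ the amount $v_i(t_i,o_i)-(V-V_{-i})$ is buyer-truthful. The buyers' utilities sum to at most $V$.
\end{lemma}

\begin{proof}
Whatever she reports, buyer $i$ receives the objective value of the chosen outcome at her true type, minus $V_{-i}$. Truthful reporting maximizes this and gives $V-V_{-i}\ge0$. Deleting her part from $o$ shows that $V-V_{-i}\le v_i(t_i,o_i)-\psi(o_i)$. Now sum over $i$.
\end{proof}

In a trade market the same lemma holds with the two sides exchanged.

\section{Technical Overview}

The argument of \cite{BCWWX26} plants every agent and keeps the trades whose two endpoints were planted. This works because virtual values are additive over trades, and it is all we need for the random offerer. For a subadditive buyer, the virtual valuation is a signed combination of set functions, and deleting a few items can change it arbitrarily. We therefore dualize only the sellers' constraints and handle the buyers with explicit mechanisms.

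\paragraph{Step 1: Replacing the sellers by virtual costs.}
Duality gives a multiplier $\beta$ and additive virtual costs $\psi$. The optimal GFT is at least $\wel+\beta\,\prof$ for every buyer-truthful auction, where welfare and profit are measured net of $\psi$. This auction may ignore the sellers' incentives.

\paragraph{Step 2: The welfare--margin decomposition.}
Run each seller's chain for an exponential time. The \emph{margin} of an item is its true cost at the start minus its virtual cost at the end, and it has mean zero. If the positive margins on the first-best items are small, then so are the negative ones, and VCG against $\psi$ has high welfare. The remaining case is that the positive margins are large.

\paragraph{Step 3: Collecting the margins.}
We plant each seller's final type with probability $1/(1+\beta)$ and price her items at their initial costs. The multiplier on profit makes up for this thinning. Subadditivity ensures that a buyer can afford every subset of her first-best bundle at these prices. She may prefer a bundle of low margin, so we require a minimum total margin from each purchase. Independence across items guarantees that some threshold collects a constant fraction of the available margin.

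\paragraph{Why independence is needed.}
If one hidden variable sets the scale of a buyer's whole valuation, no threshold suits all her types. A high type can take the bundle meant for a lower type, and paying her to refrain costs more than the sellers can be charged. Appendix~\ref{app:impossible} turns this into a counterexample for all mechanisms.

\section{The Random-Offerer Mechanism}\label{sec:ro}

The \emph{buyers' profit} of a mechanism is their expected value minus the expected payments to sellers. The \emph{sellers' profit} is the buyers' expected payments minus the expected costs. Thus
\[
\Pi_B=\gft-\sum_{\text{sellers }s}U_s,\qquad \Pi_S=\gft-\sum_{\text{buyers }i}U_i .
\]
A \emph{buyer-optimal} mechanism maximizes $\Pi_B$ among admissible mechanisms, and $\Pi_B^*$ is its profit. Define \emph{seller-optimal} and $\Pi_S^*$ likewise. The random offerer $\cM_{\mathrm{rand}}$ runs one of each with probability $1/2$, and is therefore admissible.

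\begin{theorem}\label{thm:ro}
In every trade market, buyer-optimal and seller-optimal mechanisms exist, and for every choice of them
\[
\gft(\cM_{\mathrm{rand}})\ \ge\ \tfrac12(\Pi_S^*+\Pi_B^*)\ \ge\ \tfrac1e\,\gft^*.
\]
For every $\varepsilon>0$ there is a finite market with one unit-demand buyer and one additive seller in which $\gft^*>0$ and every choice gives $\gft(\cM_{\mathrm{rand}})\le(1/e+\varepsilon)\gft^*$.
\end{theorem}

\subsection{Implementing the One-Sided Optima}

We first show that the offering side's constraints cost nothing. For single-dimensional markets this is due to \cite{BCWZ17}; for a single offerer, compare \cite{MT14}.

\begin{lemma}\label{lem:implement}
In a finite trade market, $\Pi_B^*$ equals the maximum of $\Pi_B$ subject only to BIC and IIR for the sellers. Moreover, there are $1$-generators for the sellers such that
\[
\Pi_B^*=\E\Big[\max_{o\in O}\sum_{j\in o}\big(v_j-(c_j-Lc_j)\big)\Big],
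\]
where $L$ is the generator of the seller in trade $j$. The symmetric statement holds for $\Pi_S^*$, with summand $(v_j-Lv_j)-c_j$ and $1$-generators for the buyers.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:dual}(b) to the relaxed problem, with $\beta=1$ and $\Phi=\gft$. Its value is $\E[V]$, where $V$ is the displayed maximum. Take an optimal solution. By Lemma~\ref{lem:dual}(a), its profit $\E[V]$ is at most the expected value of the displayed sum under its allocation. Hence it selects a maximizer at every profile.

Keep the sellers' payments, and charge the buyers as in Lemma~\ref{lem:vcg} with $\psi_j=c_j-Lc_j$. The result is BIC and IIR for everyone. Also $\sum_iU_i\le\E[V]=\gft-\sum_sU_s$, which is (WBB).
\end{proof}

This is consistent with the deficit found in \cite{RTZ26}. Their VCG rule re-optimizes the seller-facing mechanism when a buyer is removed, whereas ours holds the virtual costs fixed.

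\subsection{Approximating the First Best via Both Profits}

\begin{lemma}\label{lem:e}
In a finite trade market, $\Pi_S^*+\Pi_B^*\ge(2/e)\gft^*$.
\end{lemma}

\begin{proof}
Use the generators of Lemma~\ref{lem:implement}. Draw a profile $t(0)$ from the prior, let $o^*$ be a first-best outcome for it, and run the agents' chains independently. Let $A(r)$ be the expected total value of $o^*$ at the buyers' types at time $r$. Let $C(r)$ be its expected total cost at the sellers' types at time $r$. Then $A(0)-C(0)=\gft^*$. Since $o^*$ depends only on $t(0)$, the derivatives $A'$ and $C'$ are obtained by replacing $v_j$ with $Lv_j$ and $c_j$ with $Lc_j$.

Fix $r\in[0,1]$. By Lemma~\ref{lem:density}, we can plant each buyer's time-$r$ type with probability $e^{-r}$, and each seller's time-$(1-r)$ type with probability $e^{-(1-r)}$. The trades of $o^*$ with both endpoints planted form a feasible outcome. Each trade survives with probability $1/e$, independently of the chains. Using this outcome in the two formulas of Lemma~\ref{lem:implement} gives
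\[
e\,\Pi_S^*\ge A(r)-A'(r)-C(1-r),\qquad e\,\Pi_B^*\ge A(r)-C(1-r)+C'(1-r).
\]
Weight these by $1-r$ and $r$, and integrate:
\[
\frac e2(\Pi_S^*+\Pi_B^*)\ge\int_0^1\!\big(A(r)-(1-r)A'(r)\big)dr-\int_0^1\!\big(C(r)-(1-r)C'(r)\big)dr=A(0)-C(0).\qedhere
\]
\end{proof}

\subsection{A Tight Bilateral Instance}

We start from a discrete form of the exponential example of \cite{BM16,BWZ26}. We then add inferior versions of the item, which let either offerer extract all the surplus she creates.

Fix integers $h\ge3$ and $K\geq1$, and put $\rho=1-1/h$, $d=h-2$ and $P=K+h$. The buyer's type $k$ and the seller's type $\ell$ lie in $\{0,\dots,K\}$, with $\Pr[k\ge j]=\Pr[\ell\ge j]=\rho^j$. The buyer is unit-demand and the seller is additive. The items are as follows, for $0\le j<K$:
\[
\begin{array}{c|cc}
\text{item}&\text{value}&\text{cost}\\\hline
g&P+k&P+K-\ell\\
g_j&P+\min(k,j)-d&P+K-\ell\\
g_j'&P+k&P+K-\min(\ell,j)+d
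\end{array}
\]
A bundle of two or more items has value at most $P+K$ and cost at least $2P$. Hence $\gft^*=\E(k+\ell-K)^+$.

\begin{lemma}\label{lem:tight}
In this market, $\gft(\cM_{\mathrm{rand}})/\gft^*\to\rho^d$ as $K\to\infty$, for every choice of the optimal mechanisms.
\end{lemma}

\begin{proof}
Let $L$ jump from $k$ to $k+1$ at rate $h-1$ for $k<K$. The probability flow across this jump is $\rho^{k+1}$, so $L$ is a $1$-generator. By Lemma~\ref{lem:dual}(a), a mechanism's profit $\Pi_S$ is at most its expected virtual surplus $v-Lv-c$.

Values are nondecreasing in $k$, so bundles of two or more items have negative virtual surplus. For $k<K$, the unique best item is $g_k$, with virtual surplus $k+\ell-K-d$; the item $g$ gives one less. For $k=K$, the unique best item is $g$, with virtual surplus $\ell$. In both cases the virtual surplus of the best item equals its true surplus.

Consider selling each type her best item, at a price equal to her value, whenever this surplus is positive. No buyer type gains from misreporting, so this rule attains the upper bound. By Lemma~\ref{lem:implement}, $\Pi_S^*$ equals that bound. Every seller-optimal mechanism therefore maximizes virtual surplus at each profile, and has
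\[
\gft=\E\big[(k+\ell-K-d)^+\one_{k<K}+\ell\,\one_{k=K}\big].
\]
The same argument, using the items $g_j'$, gives the same GFT for every buyer-optimal mechanism.

Profiles with $k=K$ or $\ell=K$ contribute at most $2h\rho^K$ to this expression and to $\gft^*$. For $y\ge1$, there are $(K-1-y)^+$ other profiles with $k+\ell-K=y$, each of probability $(1-\rho)^2\rho^{K+y}$. The ratio thus tends to
$\sum_{y\geq1}(y-d)^+\rho^y\big/\sum_{y\geq1}y\rho^y=\rho^d$.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:ro}]
Applying Lemma~\ref{lem:limit} to a maximizing sequence in a fixed market shows that both optima are attained. The first inequality follows from (IIR). The second is Lemma~\ref{lem:e} for finite markets. For a general market, take the finite approximations of Lemma~\ref{lem:approx} and apply Lemma~\ref{lem:limit} to their seller-optimal and buyer-optimal mechanisms, along a common subsequence. The two limits are admissible, and their profits sum to at least $(2/e)\gft^*$. Tightness follows from Lemma~\ref{lem:tight}, because $(1-1/h)^{h-2}\to1/e$.
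\end{proof}

\section{Multiple Sellers and Subadditive Buyers}\label{sec:many}

We now state the main theorem and the result that delimits it.

\begin{theorem}\label{thm:main}
Every combinatorial market whose buyers are subadditive over independent items has an admissible mechanism with $\gft\ge\gft^*/8$. If the market is finite, the mechanism can also be taken buyer-truthful.
\end{theorem}

\begin{theorem}\label{thm:impossible}
For every $\varepsilon>0$ there is a finite combinatorial market with single-item sellers and one buyer, all of whose valuations are monotone and submodular, in which $\gft^*>0$ and every admissible mechanism has $\gft\le\varepsilon\,\gft^*$.
\end{theorem}

Theorem~\ref{thm:impossible} is proved in Appendix~\ref{app:impossible}. Until the end of Section~\ref{sec:final}, fix a finite market as in Theorem~\ref{thm:main}. Write $t$ for the buyers' types and $\sigma=(\sigma_s)_s$ for the sellers' types. Let $\opt$ be the largest GFT of an admissible buyer-truthful mechanism.

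\subsection{Replacing the Sellers by Virtual Costs}

Given virtual costs $\psi_j(\sigma_s)$, where $s$ owns $j$, let $\wel$ be a mechanism's expected total value minus the expected virtual cost of the items sold. Let $\prof$ be the buyers' expected payments minus that same cost. Then $\wel-\prof=\sum_iU_i$.

\begin{lemma}\label{lem:reduce}
There are $\beta\ge0$ and $\beta$-generators $L_s$ for the sellers such that, for $\psi_j=c_j-\frac1{1+\beta}L_sc_j$, every buyer-truthful mechanism satisfies
\[
\opt\ \ge\ \wel+\beta\,\prof\ \ge\ (1+\beta)\,\prof .
\]
The mechanism need not satisfy (WBB) or any of the sellers' constraints.
\end{lemma}

\begin{proof}
The value $\opt$ is the optimum of a feasible and bounded linear program. Let $\beta$ be an optimal multiplier for (WBB). Then $\opt$ is the maximum of $(1+\beta)\gft-\beta\sum_iU_i-\beta\sum_sU_s$ under the remaining constraints. Apply Lemma~\ref{lem:dual}(b), with $I$ the sellers and $\mathcal P$ the buyer-truthful mechanisms. It shows that $\opt$ is the maximum over $\mathcal P$ of
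\[
(1+\beta)\wel-\beta\sum_iU_i=\wel+\beta\,\prof .
\]
The second inequality holds because $U_i\ge0$.
\end{proof}

\subsection{The Welfare--Margin Decomposition}

\begin{definition}[Margins]\label{def:margin}
Independently for each seller $s$, draw $\sigma_s\sim f_s$ and an independent exponential clock $\theta_s$ of rate $1+\beta$. Run the chain $L_s$ from $\sigma_s$ for time $\theta_s$, ending at $\sigma_s'$. The \emph{margin} of an item $j$ owned by $s$ is
\[
y_j=c_j(\sigma_s)-\psi_j(\sigma_s').
\]
Draw the buyers' types $t$ independently. Let $(S_i^*)_i$ be a first-best allocation for $(t,\sigma)$, with fixed tie-breaking, and let $S^*=\bigcup_iS_i^*$. Put
\[
Y=\E\Big[\sum_{j\in S^*}y_j^+\Big].
\]
\end{definition}

Call a clock \emph{early} if $(1+\beta)\theta_s\le\ln(24/5)$. This has probability $19/24$.

\begin{lemma}\label{lem:clock}
(i) $\E[y_j\mid\sigma_s]=0$. (ii) The law of $\sigma_s'$ is at most $(1+\beta)f_s$. (iii) Conditional on $\theta_s$ being early, the law of $\sigma_s'$ is at most $2f_s$.
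\end{lemma}

\begin{proof}
As a function of $\sigma_s$, the conditional mean of $\psi_j(\sigma_s')$ is
\[
\int_0^\infty e^{-(1+\beta)r}e^{rL_s}\big((1+\beta)c_j-L_sc_j\big)\,dr=\Big[-e^{-(1+\beta)r}e^{rL_s}c_j\Big]_0^\infty=c_j .
\]
This proves (i). By Lemma~\ref{lem:density}, the joint density of $(\theta_s,\sigma_s')$ at time $r$ is at most $(1+\beta)e^{-r}f_s$. Integrating gives (ii). Bounding $e^{-r}$ by $1$ and integrating over early times gives (iii), since $\frac{24}{19}\ln\frac{24}5<2$.
\end{proof}

The next lemma says that the first best is covered by welfare at virtual costs together with the positive margins.

\begin{lemma}\label{lem:decomp}
$\gft^*\le2\,\opt+\frac{24}{19}Y$.
\end{lemma}

\begin{proof}
The mechanism of Lemma~\ref{lem:vcg} has $\wel=\E[V]$ and $\prof\ge0$. So $\opt\ge\E[V]$ by Lemma~\ref{lem:reduce}.

To bound $\E[V]$, run the experiment of Definition~\ref{def:margin} conditioned on all clocks being early. The sellers remain independent, and the law of $(t,\sigma)$ is unchanged. By Lemma~\ref{lem:clock}(iii), we can plant each $\sigma_s'$ with probability $1/2$. Let $R$ be the set of items of planted sellers, and let $g_i(S)=v_i(t_i,S)-\sum_{j\in S}c_j(\sigma)$. Giving $S_i^*\cap R$ to each buyer $i$ shows that, at the planted profile,
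\[
V\ge\sum_ig_i(S_i^*\cap R)+y(S^*\cap R).
\]

Subadditivity gives $g_i(S_i^*\cap R)+g_i(S_i^*\setminus R)\ge g_i(S_i^*)$. The set $R$ is independent of $(t,\sigma,\sigma')$ and has the same law as its complement. As in \cite{Feige09}, the first sum therefore has expectation at least $\gft^*/2$.

For the second term, Lemma~\ref{lem:clock}(i) gives, in the unconditioned experiment,
\[
\E[y_j\mid\sigma_s,\ \theta_s\text{ early}]=-\tfrac{24}{19}\,\E[y_j\one_{\theta_s\text{ not early}}\mid\sigma_s]\ge-\tfrac{24}{19}\,\E[y_j^+\mid\sigma_s].
\]
The set $S^*$ depends only on $(t,\sigma)$, and each item lies in $R$ with probability $1/2$. So the second term has expectation at least $-\frac{12}{19}Y$. Hence $\opt\ge\frac12\gft^*-\frac{12}{19}Y$.
\end{proof}

\section{Approximating the Margin via Minimum-Purchase Menus}\label{sec:menus}

This section involves only the buyers. Fix a set of items with known prices $p_j\geq0$ and known margins $y_j>0$. A bundle $S$ is \emph{acceptable} to type $t_i$ if $v_i(t_i,S')\ge p(S')$ for every $S'\subseteq S$. Subsets of acceptable bundles are acceptable, and acceptability of $S$ depends only on $(t_{ij})_{j\in S}$.

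\begin{definition}[Minimum-purchase menu]
The menu on a set $R$ with threshold $F>0$ offers every bundle $S\subseteq R$ with $y(S)\ge F$, at price $p(S)$. The buyer takes an offered bundle of maximum utility if that utility is nonnegative, with fixed tie-breaking. Otherwise she takes nothing.
\end{definition}

Our mechanism visits the buyers in order. It offers each buyer the minimum-purchase menu on the remaining items that maximizes the expected margin of her purchase under her prior. There are finitely many distinct menus, so a best one exists. Her menu does not depend on her report, so the mechanism is buyer-truthful.

\begin{proposition}\label{prop:menus}
Let $t\mapsto(S_1(t),\dots,S_n(t))$ be any allocation rule for these items such that $S_i(t)$ is always acceptable to $t_i$. Then the set $D$ of items sold by the mechanism satisfies
\[
\E[y(D)]\ge\frac4{19}\,\E\Big[\sum_iy(S_i(t))\Big].
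\]
\end{proposition}

We first treat one buyer. Let $h_i(t_i,R)$ be the largest margin of an acceptable subset of $R$.

\begin{lemma}\label{lem:single}
For each buyer $i$ and set $R$, the best minimum-purchase menu on $R$ has expected margin at least $\frac4{15}\E[h_i(t_i,R)]$.
\end{lemma}

\begin{proof}
Write $h=h_i(t_i,R)$, and let $r$ be the best expected margin. If $h\ge F$, the buyer purchases from the menu with threshold $F$. Thus
\begin{equation}\label{eq:tail}
F\cdot\Pr[h\ge F]\le r\qquad\text{for all }F>0 .
\end{equation}
If $r=0$, then $h=0$ almost surely and we are done. Otherwise, rescale the margins so that $r=1$.

Let $A_j$ be the event $v_i(t_i,\{j\})\ge p_j$. Let $Z$ be the maximum of $\sum_{j\in S}\min(y_j,1)$ over acceptable $S\subseteq R$. The event $A_j$ holds for every item of an acceptable bundle, so
\[
Z\le h\le Z+\sum_{j\in R}(y_j-1)^+\one_{A_j}.
\]
We bound the expectation of the last sum by $1$, and that of $Z$ by $11/4$.

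\smallskip\noindent\emph{The tail.}
Fix $F>1$, and let $q$ be the probability of a purchase at threshold $F$. Then $q\le1/F<1$. For $j\in R$ with $y_j\ge F$, let $B_j$ be the event that every offered bundle not containing $j$ has negative utility. This event does not depend on $t_{ij}$, so it is independent of $A_j$. Also $\Pr[B_j]\ge1-q$.

On $A_j\cap B_j$ the buyer purchases a bundle containing $j$. These events are disjoint for different $j$, because $B_j$ excludes $A_{j'}$ whenever $j'\ne j$ and $y_{j'}\ge F$. Every purchase has margin at least $F$, so
\[
1\ge Fq+(1-q)\sum_{j\in R}(y_j-F)^+\Pr[A_j].
\]
Since $Fq\ge q$, the sum is at most $1$. Now let $F\downarrow1$.

\smallskip\noindent\emph{The core.}
Let $\mu=\E[Z]$, and assume $\mu>1$. Let $Z_j$ be the maximum defining $Z$ with item $j$ excluded; it does not depend on $t_{ij}$. If $S$ attains $Z$, then $0\le Z-Z_j\le\min(y_j,1)\one_{j\in S}$. The Efron--Stein inequality \cite{ES81} gives
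\[
\operatorname{Var}(Z)\le\sum_j\E[(Z-Z_j)^2]\le\mu .
\]
For $H\ge1$ and $z\ge0$ we have $2Hz-z^2\le\int_0^H2(H-x)\one_{z\ge x}\,dx$. Take expectations at $z=Z$. By \eqref{eq:tail}, $\Pr[Z\ge x]\le\min(1,1/x)$, and so
\[
2H\mu-\mu^2-\mu\le\int_0^H2(H-x)\min(1,1/x)\,dx=1+2H\ln H .
\]
Choosing $H=e^{\mu-1}$ yields $2e^{\mu-1}\le\mu^2+\mu+1$. This fails at $\mu=11/4$, where the left side exceeds $11.5$ and the right side is $11.3125$. Beyond that point the left side grows faster. Hence $\mu<11/4$, and $\E[h]\le15/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:menus}]
Let $R_i$ be the set of items remaining at buyer $i$'s turn. It depends only on the types of earlier buyers. By Lemma~\ref{lem:single},
\[
\tfrac{15}4\,\E[y(D)]\ge\sum_i\E[h_i(t_i,R_i)].
\]
Put $q_{ij}=\Pr[j\in S_i(t)]$, so that $\sum_iq_{ij}\le1$. Let $t'$ be an independent copy of $t$. The bundle $S_i(t_i,t'_{-i})$ is acceptable to $t_i$ and independent of $R_i$. Intersecting it with $R_i$ gives
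\[
\sum_i\E[h_i(t_i,R_i)]\ge\sum_{i,j}y_jq_{ij}\Pr[j\notin D]\ge\E\Big[\sum_iy(S_i(t))\Big]-\E[y(D)].
\]
Combining the two displays proves the proposition.
\end{proof}

\section{Final Assembly}\label{sec:final}

\begin{lemma}\label{lem:margin}
$\opt\ge\frac4{19}Y$.
\end{lemma}

\begin{proof}
Run the sellers' experiment of Definition~\ref{def:margin} without conditioning. By Lemma~\ref{lem:clock}(ii), we can plant each $\sigma_s'$ with probability $1/(1+\beta)$, obtaining a profile $\hat\sigma$ with the true prior.

Define a mechanism as follows. Given the sellers' reports $\hat\sigma$, sample $\sigma$, $\sigma'$ and the coins from their conditional law given $\hat\sigma$. Let $R$ be the set of items that have a planted owner and $y_j>0$. Sell $R$ by the mechanism of Section~\ref{sec:menus}, with prices $p_j=c_j(\sigma)$ and margins $y_j$. The sampling does not involve the buyers, so this mechanism is buyer-truthful. Each sold item earns $p_j-\psi_j(\hat\sigma)=y_j$ above its virtual cost.

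We claim that $S_i^*$ is acceptable at these prices. For $S'\subseteq S_i^*$, returning $S'$ to the sellers cannot improve the first-best allocation. With subadditivity, this gives
\[
p(S')\le v_i(t_i,S_i^*)-v_i(t_i,S_i^*\setminus S')\le v_i(t_i,S').
\]
So for fixed $\sigma$, $\sigma'$ and coins, Proposition~\ref{prop:menus} applies to the rule $t\mapsto(S_i^*\cap R)_i$. The coins are independent of $(t,\sigma,\sigma')$, and therefore
\[
\prof\ge\frac4{19}\,\E[y(S^*\cap R)]=\frac4{19}\cdot\frac Y{1+\beta}.
\]
Lemma~\ref{lem:reduce} gives $\opt\ge(1+\beta)\prof$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a finite market, Lemmas~\ref{lem:decomp} and~\ref{lem:margin} give
\[
\gft^*\le2\,\opt+\frac{24}{19}\cdot\frac{19}4\,\opt=8\,\opt .
\]
For a general market, apply this to the finite approximations of Lemma~\ref{lem:approx} and pass to the limit by Lemma~\ref{lem:limit}.
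\end{proof}

\begin{thebibliography}{BCWWX26}
\small
\bibitem[BCWWX26]{BCWWX26} D.~Bergemann, Y.~Cai, K.~Wang, J.~Wu, and R.~Xu. Second-best trade is half efficient in multidimensional markets. arXiv:2611.14489, 2026.
\bibitem[BCWZ17]{BCWZ17} J.~Brustle, Y.~Cai, F.~Wu, and M.~Zhao. Approximating gains from trade in two-sided markets via simple mechanisms. \emph{EC}, 2017.
\bibitem[BILW20]{BILW20} M.~Babaioff, N.~Immorlica, B.~Lucier, and S.~M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. \emph{J. ACM}, 2020.
\bibitem[BLWZ26]{BLWZ26} X.~Bei, B.~Li, W.~Wu, and S.~Zhou. Second-best gains from trade in matching markets. arXiv:2609.18724, 2026.
\bibitem[BM16]{BM16} L.~Blumrosen and Y.~Mizrahi. Approximating gains-from-trade in bilateral trading. \emph{WINE}, 2016.
\bibitem[BRTW26]{BRTW26} M.~Babaioff, A.~Rubinstein, X.~Tan, and K.~Wang. Approximating gains-from-trade in matching markets. arXiv:2604.00129, 2026.
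\bibitem[BWZ26]{BWZ26} X.~Bei, W.~Wu, and S.~Zhou. The power of simple mechanisms: A tight $e$-approximation for gains from trade in matching markets. arXiv:2609.37997, 2026.
\bibitem[CDW21]{CDW21} Y.~Cai, N.~Devanur, and S.~M. Weinberg. A duality-based unified approach to Bayesian mechanism design. \emph{SIAM J. Comput.}, 2021.
\bibitem[CGK+20]{CGK20} R.~Colini-Baldeschi, P.~Goldberg, B.~de~Keijzer, S.~Leonardi, T.~Roughgarden, and S.~Turchetta. Approximately efficient two-sided combinatorial auctions. \emph{ACM Trans. Econ. Comput.}, 2020.
\bibitem[CGMZ21]{CGMZ21} Y.~Cai, K.~Goldner, S.~Ma, and M.~Zhao. On multi-dimensional gains from trade maximization. \emph{SODA}, 2021.
\bibitem[DFL+21]{DFL21} P.~D\"utting, F.~Fusco, P.~Lazos, S.~Leonardi, and R.~Reiffenh\"auser. Efficient two-sided markets with limited information. \emph{STOC}, 2021.
\bibitem[DMSW22]{DMSW22} Y.~Deng, J.~Mao, B.~Sivan, and K.~Wang. Approximately efficient bilateral trade. \emph{STOC}, 2022.
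\bibitem[ES81]{ES81} B.~Efron and C.~Stein. The jackknife estimate of variance. \emph{Ann. Statist.}, 1981.
\bibitem[Fei22]{Fei22} Y.~Fei. Improved approximation to first-best gains-from-trade. \emph{WINE}, 2022.
\bibitem[Feig09]{Feige09} U.~Feige. On maximizing welfare when utility functions are subadditive. \emph{SIAM J. Comput.}, 2009.
\bibitem[FGL15]{FGL15} M.~Feldman, N.~Gravin, and B.~Lucier. Combinatorial auctions via posted prices. \emph{SODA}, 2015.
\bibitem[Jo26]{Jo26} S.~Jo. Tighter bounds for the random-offerer mechanism in bilateral trade. arXiv:2607.13959, 2026.
\bibitem[KK18]{KK18} J.~Kleinberg and R.~Kleinberg. Delegated search approximates efficient search. \emph{EC}, 2018.
\bibitem[LQRW26]{LQRW26} Z.~Liu, Y.~Qin, Z.~Ren, and Z.~Wang. Second-best bilateral trade is $1/2$ efficient. arXiv:2606.03849, 2026.
\bibitem[LQW26]{LQW26} Z.~Liu, Y.~Qin, and Z.~Wang. From bilateral trade to matching markets: Sharp gains from trade. arXiv:2609.30702, 2026.
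\bibitem[MS83]{MS83} R.~Myerson and M.~Satterthwaite. Efficient mechanisms for bilateral trading. \emph{J. Econ. Theory}, 1983.
\bibitem[MT14]{MT14} T.~Mylovanov and T.~Tr\"oger. Mechanism design by an informed principal: Private values with transferable utility. \emph{Rev. Econ. Stud.}, 2014.
\bibitem[RTZ26]{RTZ26} A.~Rubinstein, X.~Tan, and Z.~Zhou. Approximately efficient multidimensional bilateral trade. arXiv:2609.02872, 2026.
\bibitem[RW18]{RW18} A.~Rubinstein and S.~M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. \emph{ACM Trans. Econ. Comput.}, 2018.
\bibitem[Sam84]{SC84} E.~Samuel-Cahn. Comparison of threshold stop rules and maximum for independent nonnegative random variables. \emph{Ann. Probab.}, 1984.
\bibitem[SC26]{SC26} H.~Shang and J.~Chen. An improved upper bound for the random-offerer mechanism in bilateral trade via recursive hard instances. arXiv:2610.06547, 2026.
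\end{thebibliography}

\appendix

\section{Missing Proofs from Section~\ref{sec:prelim}}\label{app:general}

\subsection{General Type Spaces}

Consider markets with the same outcomes, type spaces and priors, but with functions $w_a^k$ in place of $w_a$. We say that they \emph{converge} to the original market if $\E\|w_a^k-w_a\|_\infty\to0$ for every $a$, where the norm is over outcomes. Their first-best values then converge as well.

\begin{lemma}\label{lem:approx}
Every trade market is a limit of finite trade markets. The same holds for combinatorial markets with buyers subadditive over independent items.
\end{lemma}

\begin{proof}
For each type space, take increasingly fine finite partitions that generate its Borel sets. For a buyer with independent items, use products of such partitions of her coordinate spaces. Replace every value and cost by its conditional expectation given the agent's cell. Types in null cells are treated as belonging to a fixed non-null cell, coordinatewise in the product case. The cells then serve as finitely many types, and $L^1$ convergence follows from the martingale convergence theorem.

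Conditional expectation preserves nonnegativity, additivity and subadditivity. By independence of the coordinates, the new value of a bundle depends only on the cells of its items, and these cells are independent.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\cM^k$ be admissible mechanisms for a sequence of markets that converges to a given market. Then the given market has an admissible mechanism $\cM$ such that, along a subsequence, $\gft(\cM^k)\to\gft(\cM)$ and $U_a(\cM^k)\to U_a(\cM)$ for every $a$.
\end{lemma}

\begin{proof}
Let $P_a^k(t_a)$ be the interim amount charged to $a$ in $\cM^k$. For $z\in\R^O$, define
\[
\phi_a^k(z)=\max\Big\{z_\varnothing,\ \sup_{t_a}\big(\langle z,X_a^k(t_a)\rangle-P_a^k(t_a)\big)\Big\}.
\]
By (BIC) and (IIR), the interim utility of type $t_a$ is $\phi_a^k(w_a^k(t_a))$, and $X_a^k(t_a)$ is a subgradient of $\phi_a^k$ at that point. The function $\phi_a^k$ is convex and satisfies
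\begin{equation}\label{eq:lip}
\phi_a^k(z)-\phi_a^k(z')\le\max_o(z_o-z_o').
\end{equation}
Since $0\le U_a(\cM^k)\le\gft(\cM^k)$, the numbers $\phi_a^k(0)$ are bounded. By the Arzel\`a--Ascoli and Banach--Alaoglu theorems, there is a subsequence along which $\phi_a^k\to\phi_a$ pointwise and $x^k\to x$ weak-$*$ in $L^\infty$. We may take $x$ to be a lottery at every profile.

The $L^1$ convergence of $w_a^k$ gives $\gft(\cM^k)\to\E\sum_aw_a(t_a,x(t))$. Together with \eqref{eq:lip} and dominated convergence, it also gives $\phi_a^k(w_a^k)\to\phi_a(w_a)$ in $L^1$. Note that $\phi_a(w_a(t_a))\ge0$ for every type.

For fixed $z$, integrate the inequality $\phi_a^k(z)\ge\phi_a^k(w_a^k)+\langle z-w_a^k,X_a^k\rangle$ over any measurable set of types, and take limits. Doing so for a countable dense set of $z$ shows that $X_a(t_a)\in\partial\phi_a(w_a(t_a))$ outside a Borel null set $N_a$.

It remains to treat the null types. Since $\phi_a$ also satisfies \eqref{eq:lip}, all its subgradients are lotteries over $O$. If exactly one agent $a$ reports a type in $N_a$, use the minimum-norm subgradient of $\phi_a$ at $w_a(t_a)$, which is a Borel function of $t_a$. If several do, use $\varnothing$. This does not alter the interim allocation of any type outside the null sets, and now $X_a(t_a)\in\partial\phi_a(w_a(t_a))$ for every type.

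Charge $a$ the amount $\langle w_a(t_a),X_a(t_a)\rangle-\phi_a(w_a(t_a))$. Her interim utility is then $\phi_a(w_a(t_a))$, so (BIC) and (IIR) hold. Finally, (WBB) is preserved in the limit.
\end{proof}

\subsection{Nonnegative Payments}

\begin{lemma}
The allocation rule of an admissible mechanism can be implemented admissibly with nonnegative payments from buyers and to sellers. In a finite market, buyer-truthfulness can be preserved as well.
\end{lemma}

\begin{proof}
Replace all payments by their interim expectations. A seller then receives her utility plus her expected cost, which is nonnegative. Suppose that the infimum of a buyer's payment is $-b<0$. Values are nonnegative, so (BIC) implies that each of her types has utility at least $b$. In particular $b$ is finite, and raising all her payments by $b$ preserves admissibility. For a buyer-truthful mechanism, keep the buyers' ex-post payments and make this shift separately for each report of the other agents.
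\end{proof}

\section{Missing Proof from Section~\ref{sec:many}}\label{app:impossible}

\begin{proof}[Proof of Theorem~\ref{thm:impossible}]
Fix an integer $K\geq1$. We choose integers $N$, $Q$ and $P$ sufficiently large, in that order. The items form groups $G_0,\dots,G_K$, with $|G_\ell|=n_\ell=2^\ell N$, and each item has its own seller. Every agent's type is drawn independently from the law $\pi$ on $\{0,\dots,K\}$ with $\pi(k)=2^{-k-1}$ for $k<K$ and $\pi(K)=2^{-K}$.

A seller of type $k$ has cost $P-2^k$. The buyer of type $k$ has value $P|S|+g_k(S)$, where
\[
g_k(S)=\sum_{\ell<k}2(n_k-n_\ell)\one_{S\cap G_\ell\ne\varnothing}-Q\sum_{\ell>k}|S\cap G_\ell|-Q\sum_{\ell<\ell'}|S\cap G_\ell|\,|S\cap G_{\ell'}| .
\]
Each term, with its sign, is submodular, and the valuation is monotone for large $P$. Also $g_{k+1}\ge g_k$ pointwise. The mean of $2^k$ under $\pi$ is $1+K/2$, so giving $G_k$ to the buyer of type $k$ shows that
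\[
\gft^*\ge N(1+K/2)^2 .
\]

For every agent, let $L$ jump from $k$ to $k+1$ at rate $K$, for $k<K$. This is a $K$-generator for $\pi$. By (WBB) and Lemma~\ref{lem:dual}(a), every admissible mechanism satisfies
\begin{equation}\label{eq:weak}
\gft\le(1+K)\gft-K\sum_aU_a\le\E\Big[\max_S\sum_a\big((1+K)w_a-Lw_a\big)(t_a,S)\Big].
\end{equation}
The terms involving $P$ cancel. The seller of an item in $S$ contributes $2^k$ if her type is $k<K$, and $(1+K)2^K$ if it is $K$. This contribution is positive, is at most $(1+K)2^K$, and has mean $K/2+1+K\le2(1+K)$. Let $Z_\ell$ be the sum of these contributions over $G_\ell$.

The buyer of type $k$ contributes at most $(1+K)g_k(S)$. For large $Q$, any set that incurs a penalty $Q$ therefore has a negative total. It remains to consider nonempty $S\subseteq G_\ell$ with $\ell\le k$. There $g_k(S)=2(n_k-n_\ell)$, and $g_{k+1}(S)-g_k(S)=2n_k$ if $k<K$. So the buyer contributes
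\[
2n_k(1+K\one_{k=K})-2(1+K)n_\ell .
\]
The maximum in \eqref{eq:weak} is thus at most
\[
2n_k(1+K\one_{k=K})+\sum_{\ell=0}^K\big(Z_\ell-2(1+K)n_\ell\big)^+ .
\]
The first term has mean $KN+2(1+K)N$. The mean of the $\ell$-th summand is at most the standard deviation of $Z_\ell$, which is at most $(1+K)2^K\sqrt{n_\ell}$. For large $N$ these bounds add up to at most $N$. Hence $\gft\le3(K+1)N\le(12/K)\,\gft^*$, and any $K\ge12/\varepsilon$ proves the theorem.
\end{proof}

\end{document}
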